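# Box-crossings for bond percolation with spatially varying self-dual parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give each upward triangle of the triangular lattice its own triple of edge-probabilities, chosen on the critical surface. We prove box-crossing (RSW) inequalities whenever the triples form a macroscopically Hölder function of position with exponent greater than $3/8$. Their oscillation need not be small. The same holds on the square and hexagonal lattices, and on the triangular lattice the number $3/8$ cannot be lowered. These models are in general neither isoradial nor periodic. The main step is a bound of order $r^{-2}$ for the effect, at distance $r$, of moving one triple along the critical surface.

## 1. Introduction and results

### 1.1. Overview

Grimmett and Manolescu [8, Theorem 1.3] established the box-crossing property at every point of the critical surfaces of the square, triangular and hexagonal lattices. Their method, the transport of open paths by star–triangle moves, also covers certain layered models [8], isoradial graphs with the bounded-angles and square-grid properties [10], and related random-cluster models [6]. It has since led to the equality of scaling limits across doubly periodic isoradial graphs [5, 11], and the limit on the square lattice has been identified in [15]. A separate line of work obtains crossing estimates from symmetry and positive association; see [13].

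Neither approach applies when the parameters move freely on the critical surface from place to place. For example, let the edges of $\mathbb Z^2$ to the right of and above $x$ be open with probabilities $q(x/L)$ and $1-q(x/L)$, where $q$ is smooth. This measure has no symmetry. Its rhombi generally form a curved surface, so it is not isoradial. Kesten's near-critical theory [12] tolerates changes of about $L^{-3/4}$ in a box of size $L$, whereas here the changes have order $1$. For a related model with macroscopically varying geometry, box-crossing is an assumption in Beffara's work [2].

The purpose of this paper is to prove box-crossing for such models, and to find how much regularity is needed.

We use the star–triangle transformation only in the translation-invariant model, and in differentiated form. This gives a conservation law, in the spirit of Sutherland [18] and of the discrete stress tensor of Chelkak, Glazman and Smirnov [4]. We combine it with the exploration argument of Schramm and Smirnov [16] to obtain a cancellation between pivotal probabilities. An induction over scales then converts the cancellation into crossing estimates.

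Section 2 contains the conservation law and the known results that we use. The cancellation is proved in Section 3, the main theorem in Section 4, and its sharpness in Section 5.

### 1.2. Notation

Let $\mathbf i=(1,0)$ and $\mathbf j=(0,1)$, and let $|\cdot|$ be the supremum norm. We draw the triangular lattice on $\mathbb Z^2$. The *cell* $x$ is the triangle with edges
$$e^0_x=\langle x,x+\mathbf i\rangle,\qquad e^1_x=\langle x,x+\mathbf j\rangle,\qquad e^2_x=\langle x+\mathbf i,x+\mathbf j\rangle .$$
Each edge lies in exactly one cell. A triple $\mathbf p$ is *self-dual* if $p_0+p_1+p_2-p_0p_1p_2=1$. Throughout, $\varepsilon>0$ and $\Sigma$ is one of
$$\Sigma^\triangle_\varepsilon=\{\mathbf p\in[\varepsilon,1]^3\text{ self-dual}\},\qquad 
\Sigma^\square_\varepsilon=\{(0,q,1-q):\varepsilon\le q\le1-\varepsilon\}.$$

A *field* is a map $\mathbf p:\mathbb Z^2\to\Sigma$. Under $\mathbb P_{\mathbf p}$ the edges are independent, and $e^k_x$ is open with probability $p_k(x)$. For $\Sigma^\square_\varepsilon$ we delete the edges $e^0_x$, leaving the square lattice. For $\Sigma^\triangle_\varepsilon$ the dual model is the hexagonal lattice with parameters $1-\mathbf p(x)$.

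As in [10], it is convenient to describe an edge-probability by an *angle* $\phi\in[0,\pi]$:
$$p(\phi)=\frac{\sin(\phi/3)}{\sin(\phi/3)+\sin((\pi-\phi)/3)} .$$
Then $p(\pi-\phi)=1-p(\phi)$, and a triple is self-dual exactly when its angles sum to $\pi$. In these coordinates $\Sigma$ is a compact convex set $\Phi$.

We write $\Lambda_r(x)$ both for the square of radius $r$ about $x$ and for the set of edges of its cells, and $\Lambda_r=\Lambda_r(0)$. For an edge-set $E$, let $\partial E$ be the set of vertices incident to both $E$ and its complement. The *pattern* of $E$ is the partition of $\partial E$ induced by the open paths of $E$. A function or event is *tame on* $E$ if, for each configuration off $E$, it depends on $E$ only through its pattern.

**Definition 1.1.** A *box* of size $\rho N\times N$, where $\rho\ge1$, is a rectangle with these side-lengths and any position and orientation. A *crossing* joins its two sides of length $N$. A measure has the *box-crossing property* if, for each $\rho$, the probability of an open crossing is bounded away from $0$ over all such boxes with $N$ large.

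### 1.3. Main results

**Theorem 1.2.** *Let $\gamma>3/8$, $B>0$ and $\rho\ge1$. There exists $\delta=\delta(\varepsilon,\gamma,B,\rho)>0$ with the following property. If a field satisfies*
$$|\mathbf p(x)-\mathbf p(y)|\le B\,(|x-y|/L)^\gamma,\qquad x,y\in\mathbb Z^2, \tag{1.1}$$
*then every box of size $\rho N\times N$ with $10\le N\le L$ has an open crossing with probability at least $\delta$. The same holds for dual crossings.*

**Corollary 1.3.** *Suppose that $|\mathbf p(x)-\mathbf p(y)|\le B\,(|x-y|/(1+|x|))^\gamma$ for all $x,y$, where $\gamma>3/8$. Then $\mathbb P_{\mathbf p}$ and its dual have the box-crossing property.*

Constant fields give [8, Theorem 1.3], which is an input to our proof. The corollary also allows any Lipschitz function of the direction $x/|x|$, or of $\log(1+|x|)$. By [8, Propositions 4.1 and 4.2], all these models are critical.

Self-duality of every cell is not enough by itself, and the Hölder exponent is optimal.

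**Theorem 1.4.** *Let $\Sigma=\Sigma^\triangle_\varepsilon$ with $\varepsilon$ sufficiently small. The statement of Theorem 1.2 is false for every $\gamma<3/8$.*

The following cancellation is behind Theorem 1.2.

**Theorem 1.5.** *Consider a constant field with angles $(\phi_0,\phi_1,\phi_2)$. For every increasing event $A$ that is tame on $\Lambda_r$, and any two edges $e_0^k,e_0^l$ of the lattice,*
$$\big|p'(\phi_k)\,\mathbb P(e^k_0\text{ is pivotal for }A)-p'(\phi_l)\,\mathbb P(e^l_0\text{ is pivotal for }A)\big|\le C(\varepsilon)\,r^{-2}.$$

Each term separately can have the order of the four-arm probability, about $r^{-5/4}$.

The number $3/8$ arises as $1-\alpha/2$, where $\alpha=5/4$ is the four-arm exponent. The preprint [15] is used only to obtain this value. Theorem 1.5 does not depend on it, and neither do Theorem 1.2 and Corollary 1.3 for $\gamma\ge1/2$. We leave open the endpoint $\gamma=3/8$, and the optimal exponent for the square lattice alone.

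## 2. Star–triangle transformation

Constants $c,C>0$ may change from line to line. They are uniform over $\Sigma$.

### 2.1. The basic transformation and known estimates

Take a triangle whose angles $\phi_k$ sum to $\pi$. Replace it by a star, giving the angle $\pi-\phi_k$ to the leg that ends opposite edge $k$. The law of the connections between the three vertices is unchanged [8, Proposition 2.1].

Apply this to the stars dual to the cells. The dual of $\mathbb P_{\mathbf p}$ becomes, after a half-turn, the model with field $x\mapsto\mathbf p(-x)$, and paths move by a bounded distance. Thus the class (1.1) is closed under duality.

Let $\pi_4(r,R)$ be the probability that two distinct open clusters of the annulus $\Lambda_R\setminus\Lambda_r$ join its two boundaries. This is the alternating four-arm event. We use the following facts, the first three for constant fields.

**(P1)** The measure and its dual have the box-crossing property, uniformly over $\Sigma$ [8; 10, Theorem 3.1].

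**(P2)** For $\eta>0$, we have $c_\eta(r/R)^{5/4+\eta}\le\pi_4(r,R)\le C_\eta(r/R)^{5/4-\eta}$.

**(P3)** Three alternating arms cross a half-annulus of radii $r,R$ with probability at most $C(r/R)^2$. This is the universal half-plane exponent, which follows from (P1) and translation invariance; see [14].

**(P4)** Suppose a product measure, with parameters bounded away from $0$ and $1$, has primal and dual box-crossings up to scale $L$. Then arms can be separated and extended up to that scale, and $\pi_4$ is quasi-multiplicative [12; 14; 9, Section 3].

Here is the source of (P2). By [10, Section 8], it suffices to consider $\mathbb Z^2$ with $p=\frac12$. By [15], the interface loops of this model converge to whole-plane $\mathrm{CLE}_6$, large loops being matched with uniformly close ones. The same limit holds for site percolation on the triangular lattice [3]. Four arms amount to four crossings of the annulus by loops, and these survive a small perturbation if the annulus is narrowed. So the limit points of $\pi_4(n,Kn)$ lie between those of the site model for ratios $4K$ and $K/4$, which are $K^{-5/4+o(1)}$ by [17]. Now apply (P4).

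We fix $a\in(1,5/4)$, so that $\pi_4(r,R)\le C(r/R)^a$. For some $a>1$, this bound follows without [15] from Garban's appendix to [16].

### 2.2. Perturbations

A *perturbation* $\mu$ is a signed measure of total mass zero on the configurations of a finite edge-set. We write $\mu[F]$ for the integral of $F$ against the product of $\mu$ and the percolation measure on the other edges.

A *test* on $E$ is a function of the pattern of $E$ with values in $[-1,1]$. If $E$ contains the edges of $\mu$, put
$$\|\mu\|_E=\sup\{|\mu[f]|: f\text{ a test on }E\}.$$

**Lemma 2.1.** (a) *If $F$ is tame on $E$ and $z\in\mathbb R$, then*
$$|\mu[F]|\le\|\mu\|_E\,\sup_\xi|\mathbb E(F\mid\xi)-z|,$$
*where $\xi$ ranges over the configurations of $E$. In particular, $\|\mu\|_E$ is non-increasing in $E$.*

(b) $\|\mu\|_{\Lambda_R}\le2\pi_4(r,R)\,\|\mu\|_{\Lambda_r}$.

*Proof.* Part (a) holds because $\mathbb E(F\mid\xi)$ is a function of the pattern. If at most one cluster crosses $\Lambda_R\setminus\Lambda_r$, then the pattern of $\Lambda_R$ does not depend on the edges of $\Lambda_r$. So (b) follows from (a). ∎

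Let $\partial^k_x$ be the derivative of the law of $e^k_x$ with respect to its angle, and put
$$T_x=\partial^2_x-\partial^1_x .$$
This perturbation is tangent to $\Phi$. For $\Sigma^\triangle_\varepsilon$ there is a second tangent direction, $\partial^2_x-\partial^0_x$. It is the image of $T_x$ under the exchange of coordinates, so it obeys the same estimates.

### 2.3. A conservation law

Take a constant field. Let $\lozenge_x$ be the rhombus formed by the cell $x$ and the downward triangle beneath it. Add its missing diagonals as *auxiliary edges*, which are closed under $\mathbb P$. Every partition of its four vertices is then induced by some configuration. Put $\mathcal N_x=\lozenge_x\cup\lozenge_{x+\mathbf i}$.

**Proposition 2.2.** *There are perturbations $Z_x$ of $\mathcal N_x$, of total variation at most $C$, with the following properties.*

(a) *$Z_x$ annihilates every function of the partition that $\mathcal N_x$ induces on its six vertices other than $x+\mathbf i$.*

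(b) *If $F$ depends on finitely many edges, then*
$$\sum_{x:\,x_2\ge1}Z_x[F]=\sum_{x:\,x_2=0}T_x[F].$$

*Proof.* We differentiate one step of the track-exchange of [1, 10]. Replace the downward triangle of $\lozenge_x$ by a star with centre $o_x$. Its legs to $x$ and $x+\mathbf i$ have angles $\pi-\phi_1$ and $\pi-\phi_2$.

Add an edge $\langle o_x,x+\mathbf j\rangle$ of angle $t$, and decrease by $t$ the angle of the leg to $x$. Let $H_x$ be the derivative at $t=0$ of the law of the partition of the four vertices. We regard it, in a fixed way, as a perturbation of $\lozenge_x$. Define $H'_x$ similarly, using the leg to $x+\mathbf i$.

Write $\equiv$ for equality on the functions in (a). The transformation of the downward triangle gives
$$H'_x-H_x\equiv\partial^2_{x-\mathbf j}-\partial^1_{x+\mathbf i-\mathbf j}. \tag{2.1}$$

Let $y=x+\mathbf i$. Start from the graph defining $H'_x$, and also increase by $t$ the angle of $\langle o_y,y\rangle$. The triangle $(o_x,x+\mathbf j,y)$ has angles $t,\ \phi_2,\ \pi-\phi_2-t$, so we may replace it by a star. Now $y$ has degree three, with legs of angles $\pi-t,\ \pi-\phi_1+t,\ \phi_1$. Replace this star by a triangle, and rename the centre of the first star as $y$.

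In the resulting graph the edge of angle $t$ is $\langle o_y,y+\mathbf j\rangle$, and all legs have their original angles. The edges $e^2_x$ and $e^1_y$ have angles $\phi_2+t$ and $\phi_1-t$. Differentiating at $t=0$,
$$H'_x-H_y\equiv\partial^2_x-\partial^1_y. \tag{2.2}$$

By (2.1) and (2.2), part (a) holds for
$$Z_x=(\partial^2_{x-\mathbf j}-\partial^1_{x+\mathbf i-\mathbf j})-(\partial^2_x-\partial^1_{x+\mathbf i})+H_x-H_{x+\mathbf i}.$$
The sum in (b) telescopes. ∎

## 3. Proof of Theorem 1.5

The field is constant in this section. By Russo's formula and Lemma 2.1(a), Theorem 1.5 follows from the next statement.

**Theorem 3.1.** *Let $t(r)=\|T_0\|_{\Lambda_r}$. Then $t(r)\le Cr^{-2}$.*

### 3.1. Reduction to a strip

For an integer $w$, put
$$G_w=\sum_{-w\le k<w}T_{k\mathbf i},\qquad g(w)=\|G_w\|_{\Lambda_{2w}}.$$
The translates of $G_w$ by multiples of $2w\mathbf i$ are called *segments*.

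Given an integer $M$, let $S$ be the graph formed by the following cells:

- the *core* $\{|x_1|\le w^2,\ |x_2|\le3w\}$;
- the two *plates* $\{|x_1|\le Mw,\ 3w<|x_2|\le4w\}$.

The highest and the lowest vertices of $S$ are *marked*. A *strip test* is a function, with values in $[-1,1]$, of the partition of the marked vertices induced by the open paths of $S$.

**Proposition 3.2.** *For every $M$ and $\eta>0$ there exist $C$ and $c\in(0,1)$ such that, for all large $w$ and every strip test $f$,*
$$\Big|\sum_{x_2=0}T_x[f]\Big|\le\frac Cw+\eta\,g(w), \tag{3.1}$$
$$\big|T_0[f]-T_{k\mathbf i}[f]\big|\le w^{-2}+\eta\,t(2w),\qquad |k|\le cw. \tag{3.2}$$

The proof occupies Sections 3.2–3.4. We first deduce the theorem.

*Proof of Theorem 3.1.* Constants written $C_0$ do not depend on $M$ or $\eta$. Let $r=Mw$, and let $f$ be a test on $\Lambda_{2r}$.

The rectangle of cells $\{|x_1|\le r,\ |x_2|\le4w\}$ lies in both $\Lambda_{2r}$ and $S$. Detach it from the rest of $\Lambda_{2r}$ except at the marked vertices. Complete it to a copy of $S$ by attaching two corridors of new, independent edges. Let $f'$ be the same function of the partition of $\partial\Lambda_{2r}$, computed in the new graph. Given the edges outside $S$, it is a strip test, so (3.1) and (3.2) apply to $f'$.

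The two graphs differ only in the boxes $\Lambda_{5w}(\pm r\mathbf i)$, where we count each corridor as part of its box. The content of one of these boxes matters only if two clusters cross every concentric annulus with radii between $5w$ and $r/2$.

Fix the configuration $\xi$ in a further box, disjoint from these two, whose radius is at most a quarter of the distance from its centre to $\{\pm r\mathbf i\}$. It meets the above annuli only over a range of radii with bounded ratio. Hence
$$\mathbb P(f\ne f'\mid\xi)\le C_0M^{-a}. \tag{3.3}$$

*Step 1: segments.* Take $M$ odd, so that $G_r$ is a sum of $M$ segments. Let $G$ be a segment whose centre is at distance $\ell w$ from $\{\pm r\mathbf i\}$.

Suppose that $G$ is part of $G_r$ and $\ell\ge10$. In the box of radius $\ell w/4$ about its centre, $G$ has norm at most $C_0\ell^{-a}g(w)$, by Lemma 2.1(b). By (3.3),
$$|G[f-f']|\le C_0\ell^{-a}M^{-a}g(w).$$

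If $\ell<10$, the annulus of radii $12w$ and $r/2$ shows that $G[f]$ and $G[f']$ are each at most $C_0M^{-a}g(w)$ in absolute value. For a segment in a corridor we gain a further factor $e^{-c\ell}$ from (P1), since an open path must run along the corridor. The cells with $|x_1|>w^2/2$ contribute at most $Cw^2e^{-cw}$ in total.

Since $a>1$, these errors are summable in $\ell$. With (3.1), they give
$$g(Mw)\le C/w+(\eta+C_0M^{-a})\,g(w).$$
Choose $M=M_1$ with $C_0M_1^{1-a}\le\frac14$, and $\eta=1/(4M_1)$. Then $rg(r)\le C+\frac12wg(w)$. Therefore
$$g(n)\le C/n\quad\text{whenever $n$ is a power of }M_1. \tag{3.4}$$

*Step 2: a single cell.* We choose $M$ and $\eta$ afresh. By (3.3),
$$|T_0[f-f']|\le C_0M^{-a}t(r/4).$$
Let $n$ be a power of $M_1$ in $[cw/M_1,cw]$, and average (3.2) over $-n\le k<n$. Since $|G_n[f']|\le g(n)\le C/n$, we obtain
$$t(2r)\le Cw^{-2}+C_0M^{-a}\,t(r/4)+\eta\,t(2w).$$
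Put $u(n)=n^2t(n)$. Taking $w=\lfloor n/2M\rfloor$ and using the monotonicity of $t$, we find for large $n$ that
$$u(n)\le C+C_0(M^{-a}+M^2\eta)\sup_{n'\le n/2}u(n').$$
Choose $M$ large and then $\eta$ small. It follows that $u$ is bounded. ∎

### 3.2. Exploration of the plates

The following construction is that of Schramm and Smirnov [16, Section 4]; see also [7].

Represent a configuration of $S$ by tiles, three of which meet at each corner. Vertices are black, faces and the exterior are white, and an edge is black exactly when it is open. Two interfaces start from each marked vertex. Follow each until it reaches a marked vertex or first touches the core. In the second case, call its end a *tip*.

Let $\mathcal K$ be the set of explored tiles, with their colours. It depends only on the plates. Let $D$ be the component of unexplored tiles that contains the core. This is a Jordan domain and, given $\mathcal K$, its tiles have their original law.

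Between consecutive tips, the explored tiles facing the core form a chain of one colour. So the tips divide $\partial D$ into alternately black and white arcs, and the black arcs lie in the plates. Every other unexplored component has a boundary of one colour. It follows that a strip test can be written as
$$f=\Psi_{\mathcal K}(1_{A_1},\dots,1_{A_m}),\qquad|\Psi_{\mathcal K}|\le1. \tag{3.5}$$
There is one event $A_n$ for each pair of black arcs, namely that they are joined by a black path in $D$.

Let $d\le w/2$, and call $\mathcal K$ *good* if its tips are at distance at least $d$ from each other. Take $d'$ between $d$ and $w$. A tip within $d'$ of a corner of a plate requires a black arm. Elsewhere, two tips within $d$ of each other require three arms in a half-plane. By (P1) and (P3),
$$\mathbb P(\mathcal K\text{ is not good})\le C(d'/w)^c+C\,\frac{Mw}{d}\Big(\frac d{d'}\Big)^2. \tag{3.6}$$
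This is as small as we wish for suitable fixed ratios $d'/w$ and $d/w$.

Fix a good $\mathcal K$. Then $m\le C(Mw/d)^2$. A path in $D$ between two arcs must visit the two corresponding stretches of the boundary of the core. So, up to bounded additive errors:

**(G)** A path in $D$ of diameter $\varrho<d$ can join two distinct arcs only if they are adjacent and the path passes within $\varrho$ of their common tip.

From now on, $\omega$ is a fresh configuration in the whole plane. Let $A$ be the event that black arcs $I$ and $J$ are joined in $D$. The sides of this quadrilateral, in order, are $I,I',J,J'$. Distances to a side are lengths of shortest paths in $D$.

Let $s$ be a small multiple of $d$, and let $\widehat X$ be the set of tiles of $D$ within distance $12s$ of the side $X$. Let $A^+$ be the event that $A$ occurs once $\widehat I$ and $\widehat J$ are coloured black. Let $A^-$ be the event that $A$ occurs once $\widehat{I'}$ and $\widehat{J'}$ are coloured white. Thus $A^-\subseteq A\subseteq A^+$.

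The next lemma is the continuity estimate of [16, Appendix A], with the edges in one box prescribed.

**Lemma 3.3.** *For $|k|\le w^2/2$ and every configuration $\xi$ of $\Lambda_{2w}(k\mathbf i)$,*
$$\mathbb P(A^+\setminus A^-\mid\xi)\le C(s/d)^c.$$

*Proof.* We pass from $A$ to $A^+$ by colouring one side at a time. The passage to $A^-$ is the same with the colours exchanged. It therefore suffices to bound the probability that $I$ is joined to $\widehat J$ but not to $J$, whether or not $\widehat I$ has been coloured.

Explore the interface from the corner $I\cap I'$ until it first touches $\widehat J$, at a point $z$. This reveals a black path $\Gamma$ from $I$ to $z$. Join $z$ to $J$ within $\widehat J$ by a path $\sigma$ of length at most $13s$. The region between $\Gamma\cup\sigma$ and $J'$ is unexplored. Put $\varrho=\sqrt{sd}$.

If $z$ is within $10\varrho$ of the corner $J\cap J'$, then by (G) there is a black arm from distance $10\varrho$ to distance $d/4$ from that corner. This has probability at most $C(\varrho/d)^c$.

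Otherwise, by (G), no path in $D$ of diameter at most $3\varrho$ joins $\sigma$ to $J'$. Complete the unexplored region with independent tiles. With probability at least $1-C(s/\varrho)^c$, a black circuit surrounds $\sigma$ within distance $\varrho$ of $z$. Some arc of this circuit separates $\sigma$ from $J'$ in the region. That arc joins $\Gamma\cup I$ to $J$.

All the annuli used are disjoint from $\Lambda_{2w}(k\mathbf i)$, so the conditioning has no effect. ∎

### 3.3. Softened crossings

We next replace $A$ by an event $\widetilde A$ with a blurred boundary. Let $h^-(e)$ be the Euclidean distance from the edge $e$ to the complement of $D$, and $h^+(e)$ its distance in $D$ to $I\cup J$. Choose $u\in[7s,8s]$ and $v\in[2s,3s]$ uniformly and independently, and put
$$\lambda^+_e=\exp(u-h^+(e)),\qquad\lambda^-_e=\exp(v-h^-(e)),\qquad\lambda_e=\lambda^+_e+\lambda^-_e.$$

Edges outside $D$ are *forced closed*. Independently, each edge in $D$ is forced closed with probability $1-\exp(-\lambda^-_e)$. Failing that, it is *forced open* with probability $1-\exp(-\lambda^+_e)$. The other edges are *free*, and keep their states in $\omega$. An open auxiliary edge may be used only if the four sides of its rhombus are free.

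The *terminals* are the vertices within distance $6s$ of $I$, and those within $6s$ of $J$. Let $\widetilde A$ be the event that these two sets are joined by an open path.

**Lemma 3.4.** *Soften $A_1,\dots,A_m$ independently. Let $F(\omega)$ be the mean of $\Psi_{\mathcal K}(1_{\widetilde A_1},\dots,1_{\widetilde A_m})$ over the added randomness. Then*
$$\Big|\sum_{x_2=0}T_x[F]\Big|\le\frac{Cm}s .$$

*Proof.* Call $x$ *irregular* for $\widetilde A$ if $\mathcal N_x$ contains a forced edge or a terminal. Call $\mathcal N_x$ *pivotal* if, given the forcing and $\omega$ off $\mathcal N_x$, the event $\widetilde A$ depends on the lattice edges of $\mathcal N_x$.

If $\mathcal N_x$ is not pivotal, its auxiliary edges do not matter either, because a usable one can be replaced by free sides. If $x$ is not irregular, then $\widetilde A$ depends on $\mathcal N_x$ as in Proposition 2.2(a). Hence
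$$|Z_x[F]|\le C\sum_{n=1}^m\mathbb P(x\text{ is irregular and }\mathcal N_x\text{ is pivotal for }\widetilde A_n). \tag{3.7}$$

Fix one event and its values of $u,v$. Put $q_e=\mathbb P(e\text{ is free and pivotal})$ for lattice edges $e$ in $D$. We claim that
$$\mathbb P(x\text{ is irregular and }\mathcal N_x\text{ is pivotal})\le C\sum_{e\in\mathcal N_x}\lambda_eq_e. \tag{3.8}$$
When $\mathcal N_x$ is pivotal, a change of $\omega$ within $\mathcal N_x$ makes some free edge pivotal. So $\mathbb P(\mathcal N_x\text{ is pivotal})\le C\sum_{e\in\mathcal N_x}q_e$. There are now two cases.

Suppose that $\mathcal N_x$ meets the complement of $D$, or contains an edge with $\lambda_e\ge1$. Since $h^\pm$ are Lipschitz along paths in $D$, all its edges in $D$ have $\lambda_e\ge c$, and (3.8) follows.

Otherwise $\mathcal N_x$ has no terminal. It contains a forced edge with probability at most $C\min_{e\in\mathcal N_x}\lambda_e$, and none with probability at least $c$. If it is pivotal under some forcing of its edges, it is also pivotal when they are all free. This gives (3.8) again.

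By Russo's formula,
$$\frac{\partial}{\partial u}\mathbb P(\widetilde A)=\sum_e\lambda^+_e(1-p_e)\,q_e,\qquad-\frac{\partial}{\partial v}\mathbb P(\widetilde A)\ge\sum_e\lambda^-_e\,p_e\,q_e .$$
Since $u$ and $v$ range over intervals of length $s$, the mean of $\sum_e\lambda_eq_e$ is at most $C/s$. Now sum (3.7) over $x$ and use Proposition 2.2(b). ∎

### 3.4. Proof of Proposition 3.2

Both $d$ and $s$ will be fixed small multiples of $w$. Except with probability $Cw^3e^{-s}$, the forcing has the following properties:

- every edge with $h^-\le s$ is forced closed;
- no edge with $h^-\ge4s$ is forced closed;
- no edge with $h^+\ge9s$ is forced open.

The exceptional forcings change all the sums below by $o(w^{-2})$, and we disregard them.

Let $\tau_k$ shift $\omega$, but not the forcing, by $k\mathbf i$. Then
$$1_{A^-}\le1_{\widetilde A}\circ\tau_k\le1_{A^+},\qquad|k|\le s/2. \tag{3.9}$$
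For the first inequality, take the part of a crossing between the $5s$-neighbourhoods of $I$ and $J$. After the shift it stays $4s$ away from $\partial D$ and ends at terminals. For the second, take the part of a path between the $9s$-neighbourhoods of $I$ and $J$. It consists of free edges, and it remains in $D$ when the shift is undone.

Let $\bar f(\omega)$ be the mean over $\mathcal K$ of (3.5), evaluated at the fresh configuration. Then $T_x[f]=T_x[\bar f]$ for $x$ in the core. Let $\bar F$ be the mean over $\mathcal K$ of the function of Lemma 3.4, taken to be $0$ when $\mathcal K$ is not good.

Given $\eta_1>0$, choose $d/w$ by (3.6) and then $s/w$ by Lemma 3.3. By (3.9), we can arrange that
$$\big|\mathbb E(\bar f-\bar F\circ\tau_k\mid\xi)\big|\le\eta_1 \tag{3.10}$$
for $|k|\le s/2$ and every $\xi$ as in Lemma 3.3. Both functions are tame on the box of $\xi$.

Consider the segment $G$ centred at $2lw\mathbf i$. Neither $\bar f$ nor $\bar F$ depends on its box if a white path crosses the core between that box and the region $|x_1|\le(M+1)w$. By (3.10), (P1) and Lemma 2.1(a),
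$$|G[\bar f-\bar F]|\le g(w)\min\{\eta_1,\ Ce^{-c(|l|-M)}\}.$$
The cells with $|x_1|>w^2/2$ are negligible as before. For $\eta_1$ small, the sum over $l$ is at most $\eta g(w)$. Together with Lemma 3.4, this proves (3.1).

By translation invariance, $T_{k\mathbf i}[\bar F]=T_0[\bar F\circ\tau_k]$. Hence
$$T_{k\mathbf i}[f]-T_0[f]=T_{k\mathbf i}[\bar f-\bar F]+T_0[\bar F\circ\tau_k-\bar f].$$
Each term is at most $\eta_1t(2w)$ in absolute value, by (3.10). This proves (3.2). ∎

## 4. Proof of Theorem 1.2

### 4.1. Comparison of fields

We may assume $\gamma\le1$. Choose exponents with
$$\max\{1,\,2-2\gamma\}<a<a'<5/4 .$$
When $\gamma\ge\frac12$, Garban's bound supplies a suitable $a'$.

We use angle coordinates, and extend fields to real arguments by affine interpolation on triangles. For a field $\phi$ on a given region, put
$$[\phi]_r=\sup_{x\ne y}|\phi(x)-\phi(y)|\,(r/|x-y|)^\gamma .$$

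**Proposition 4.1.** *There exist $C_*$ and $\beta_0>0$ such that the following holds for all $r\ge1$. Let $\phi,\phi':\Lambda_{4r}\to\Phi$ agree off $\Lambda_r$, with $[\phi]_r,[\phi']_r\le\beta\le\beta_0$. Then*
$$|\mathbb E_\phi f-\mathbb E_{\phi'}f|\le C_*\beta$$
*for every test $f$ on $\Lambda_{4r}$.*

We record a consequence, valid at each scale $d$ for which the proposition holds. Let $\psi,\psi'$ agree off a set of diameter at most $Kd$, and let $U$ be the $10d$-neighbourhood of this set. Suppose that $[\psi]_d,[\psi']_d\le\beta'$ on $U$, and that $F$ is bounded by $1$ and tame on every box in $U$. Then
$$|\mathbb E_\psi F-\mathbb E_{\psi'}F|\le C_KC_*\beta',\qquad\text{provided }C_K\beta'\le\beta_0. \tag{4.1}$$
To see this, take a partition of unity $(\chi_n)$, with Lipschitz constants $C/d$, subordinate to boundedly many boxes of radius $d$. Apply the proposition to consecutive fields $\psi+(\chi_1+\dots+\chi_n)(\psi'-\psi)$. These take values in $\Phi$ by convexity. All interpolations between fields below use such cut-offs.

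*Proof of Theorem 1.2.* Let $r$ be large but at most a small multiple of $L$, so that $[\phi]_r$ is small. Modify $\phi$ within $\Lambda_{7r}(x)\setminus\Lambda_{2r}(x)$ so that it is constant on $\Lambda_{6r}(x)\setminus\Lambda_{3r}(x)$.

For the modified field, (P1) shows that an open path crosses $\Lambda_{8r}(x)\setminus\Lambda_r(x)$ with probability at most $1-c$. By (4.1) with $d=r/20$, this probability is at most $1-c/2$ for $\phi$. By duality, the same is true of dual paths.

Given a box of size $\rho N\times N$, take $r$ to be a small multiple of $N$. Cover its long axis by a bounded number of boxes $\Lambda_r(x)$. If no dual path crosses any of the corresponding annuli, then the box has an open crossing. Harris' inequality gives the required bound. Dual crossings are treated in the same way, and bounded $N$ is trivial. ∎

### 4.2. Proof of Proposition 4.1

We choose constants $K$, $K'$, $C_*$ and $\beta_0$, in this order. Constants $C$ do not depend on the last two. The claim is trivial for bounded $r$ if $C_*$ is large. Assume that it holds at all scales up to $r/2$, and put
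$$m(s)=\beta(s/r)^\gamma,\qquad m_s(d)=\min\{m(d),\ m(s)\,d/s\}.$$
In Steps 1 and 2, $\psi$ is a field on $\Lambda_{4r}$ with $[\psi]_r\le2\beta$, and all boxes are centred at a cell $x\in\Lambda_{3r}$. We use (4.1) only at scales below $r/K'$. Its proviso then holds if $K'$ is large, since $m(r/K')\le\beta_0K'^{-\gamma}$.

*Step 1: four arms.* We claim that
$$\pi_4^\psi(d,r)\le C(d/r)^a,\qquad1\le d\le r. \tag{4.2}$$
Let $d\ge20$ and $Kd\le r/K'$. Modify $\psi$ within $\Lambda_{Kd/2}\setminus\Lambda_{2d}$ so that it equals $\psi(x)$ on $\Lambda_{Kd/4}\setminus\Lambda_{4d}$. By (P2), and (4.1) at scale $d/20$,
$$\pi_4^\psi(d,Kd)\le CK^{-a'}+C_KC_*\beta_0\le K^{-a},$$
for $K$ large and $\beta_0$ small. Multiplying over disjoint annuli gives (4.2).

*Step 2: one cell.* Suppose also that $\psi$ has Lipschitz constant $Cm(s)/s$ on $\Lambda_s(x)$. We claim that, under $\psi$,
$$r^2\|T_x\|_{\Lambda_r(x)}\le C+CC_*\sum_d m_s(d)\,(r/d)^{2-a}, \tag{4.3}$$
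where $d$ runs through the powers of $2$ in $[1,r]$.

Let $\psi^d$ equal $\psi(x)$ on $\Lambda_d$, and $\psi$ off $\Lambda_{2d}$. The fields $\psi^d$ and $\psi^{2d}$ differ only in $\Lambda_{4d}\setminus\Lambda_d$, and both satisfy $[\,\cdot\,]_d\le Cm_s(d)$ on $\Lambda_{5d}$.

Let $32\le d\le r/K'$, and let $F$ be a test on $\Lambda_{5d}$. By (4.1) at scale $d/20$, for every configuration $\xi$ of $\Lambda_{d/4}$,
$$\big|\mathbb E_{\psi^d}(F\mid\xi)-\mathbb E_{\psi^{2d}}(F\mid\xi)\big|\le CC_*m_s(d).$$
This difference is a function of the pattern of $\xi$, and both fields are constant on $\Lambda_{d/4}$. By Theorem 3.1, the perturbation
$$T_x\otimes\mathbb P_{\psi^d}-T_x\otimes\mathbb P_{\psi^{2d}}$$
has norm at most $CC_*m_s(d)d^{-2}$ in $\Lambda_{5d}$. By Lemma 2.1(b) and (4.2), its norm in $\Lambda_r$ is at most $CC_*m_s(d)\,d^{-2}(d/r)^a$.

Now telescope over $d$. At the lower end, $\psi$ and $\psi^{32}$ differ by $Cm_s(1)$ on boundedly many cells, which contributes $Cm_s(1)r^{-a}$. At the upper end the field is constant on a box of radius comparable to $r$, so Theorem 3.1 gives $Cr^{-2}$. This proves (4.3).

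*Step 3: smoothing.* Let $\varkappa$ be a smooth probability density supported in $\Lambda_1$. Let $\sigma(x)$ be one tenth of the distance from $x$ to the complement of $\Lambda_{3r}$. For $0\le s\le r/10$, put
$$\phi_s(x)=\int\phi\big(x+\min\{s,\sigma(x)\}\,y\big)\,\varkappa(y)\,dy.$$
Then $\phi_0=\phi$, the field $\phi_s$ takes values in $\Phi$, and $[\phi_s]_r\le2\beta$.

The derivative $\partial_s\phi_s(x)$ is tangent to $\Phi$ and has size at most $Cm(s)/s$. It vanishes unless $\sigma(x)\ge s$, and in that case $\phi_s$ has Lipschitz constant $Cm(s)/s$ on $\Lambda_s(x)$. So (4.3) applies to every cell that moves. Summing over the $Cr^2$ cells,
$$\big|\mathbb E_\phi f-\mathbb E_{\phi_{r/10}}f\big|\le C\beta+CC_*\int_0^{r/10}\sum_d m(s)\,m_s(d)\Big(\frac rd\Big)^{2-a}\frac{ds}s .$$

For $d\ge s$, integrate first over $s$. For $d<s$, sum first over $d$, using $a>1$. The integral is then at most
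$$C\sum_dm(d)^2\Big(\frac rd\Big)^{2-a}+C\int_0^rm(s)^2\Big(\frac rs\Big)^{2-a}\frac{ds}s\le C\beta^2,$$
because $2\gamma>2-a$. The same estimate holds for $\phi'$.

Finally, $\phi_{r/10}$ and $\phi'_{r/10}$ agree off $\Lambda_{11r/10}$. They differ by at most $C\beta$, and have Lipschitz constant $C\beta/r$ on $\Lambda_{2r}$. Interpolate linearly between them, and apply (4.3) with $s=r/10$. Altogether,
$$|\mathbb E_\phi f-\mathbb E_{\phi'}f|\le C\beta+CC_*\beta^2 .$$
This is at most $C_*\beta$ if $C_*\ge2C$ and $\beta_0\le1/(2C)$. The induction is complete. ∎

## 5. Remaining proofs

### 5.1. Proof of Corollary 1.3

A box of size $\rho N\times N$ contains a box of size $\rho N\times N/3$ at distance at least $cN$ from the origin. Interpolate the field to a constant near the origin, without changing it off $\Lambda_{cN/2}$. The new field satisfies (1.1) with $L=N$ and a constant independent of $N$. Apply Theorem 1.2 to the narrower box. ∎

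### 5.2. Proof of Theorem 1.4

Suppose that Theorem 1.2 holds for some $\gamma<3/8$. It then holds for all larger exponents, so we may assume $\gamma>1/4$. Let $L$ be large and $\zeta=L^{-\gamma}$. We consider self-dual cells with
$$(p_0,p_2)=(2\varepsilon+u+v,\ 2\varepsilon+u-v),\qquad|u|,|v|\le\zeta .$$
For these, $1-p_1$ is close to $4\varepsilon$. Every field made of such cells satisfies (1.1), so by assumption it has uniform box-crossings up to scale $L$.

Let $A$ be the event that $\Lambda_L$ is joined to $\partial\Lambda_{4L}$. Write $I_e$ for the probability that $e$ is pivotal for $A$, and $\mathcal I=\sum_eI_e$. We shall find a field for which $\mathcal I$ is too small. The constants $c_0$, $C_0$ and those in $O(\cdot)$ are absolute.

*Step 1: a commutator.* Read a cell upwards along its edge $e^1$. Denote its five patterns as follows:

| Symbol | Pattern |
|---|---|
| $\mathbf 1$ | only $e^1$ is open |
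| $b$ | all three vertices are joined (a bridge to the right) |
| $c$ | no two vertices are joined (a cut) |
| $bc$ | only $e^0$ is open |
| $cb$ | only $e^2$ is open |

The law of the pattern is $\mathbf 1+(p_0+p_2)(b+c-2\cdot\mathbf 1)$, plus smooth terms of second order in $(p_0,p_2)$. Put
$$U=b+c-2\cdot\mathbf 1,\qquad V=bc-cb .$$
At $(u,v)=(\zeta,0)$, the part of the law that is odd in $u$ is $2\zeta(U+O(\varepsilon))$. At $(u,v)=(0,\zeta)$, the part that is odd in $v$ is exactly $\zeta qV$, where $q=1-p_1$.

Group the cells into *blocks* $\{x,x+\mathbf j\}$. Let $E$ be the event that $e^1_{x+\mathbf i}$ is open and the two edges at $x+\mathbf j$ outside the block are closed. Then $\mathbb P(E)=1-O(\varepsilon)$. On $E$ the block acts as a single cell, whose pattern is the product of its two patterns under the rules
$$b^2=b,\qquad c^2=c,\qquad bcb=b,\qquad cbc=c.$$
These rules give
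$$VU-UV=2(b-c). \tag{5.1}$$

Choose a random field, independently in each block, as follows. Let $\sigma,\sigma'$ be symmetric signs with $\mathbb E\sigma\sigma'=\theta\in[0,1]$. With probability $\frac12$, give the lower cell $(u,v)=(0,\sigma\zeta)$ and the upper cell $(\sigma'\zeta,0)$. Otherwise, give them $(\sigma\zeta,0)$ and $(0,-\sigma'\zeta)$.

The derivative in $\theta$ of the mean law of a block is $q\zeta^2Y$, where $Y$ is a perturbation of the form
$$Y=V\otimes U-U\otimes V+O(\varepsilon).$$
Writing $\mathbf E$ for the mean over fields,
$$\frac d{d\theta}\,\mathbf E\,\mathbb P_{\mathbf p}(A)=q\zeta^2\,\mathbf E\sum_{\text{blocks}}Y[1_A]. \tag{5.2}$$

*Step 2: a field with few pivotal edges.* Consider a block at distance at least $10/\varepsilon$ from $\partial\Lambda_L$ and $\partial\Lambda_{4L}$. Let $W$ consist of its six edges and the three edges defining $E$. Let $\Pi$ be the probability that $A$ depends on $W$, given the other edges. Let $\Delta$ be the probability that $E$ occurs, and that $A$ occurs if the block has pattern $b$ but not if it has pattern $c$.

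The event $E$ is independent of the edges outside $W$. So (5.1) and monotonicity give
$$Y[1_A]\ge2\Delta-C_0\varepsilon\Pi,\qquad I_e\le\Delta+C_0\varepsilon\Pi\quad\text{for $e$ in the block}. \tag{5.3}$$

The vertices of $W$ lie on three vertical lines. Let $W^+$ consist of all edges with an end on one of these lines within height $1/\varepsilon$ of the block. We claim that
$$\Pi\le C_0\,\varepsilon\sum_{e\in W^+}I_e. \tag{5.4}$$
Condition on the edges off $W^+$. Each of the following events has probability at least $c_0$.

- All non-vertical edges of $W^+$ are closed, and each of the three lines has a closed edge in $W^+$. Then $W^+$ creates no connections.
- The three lines are open throughout $W^+$ and are joined to each other within it. This event is increasing, and it joins all the vertices of $W$.

By these observations and Harris' inequality, the conditional variance of $1_A$ is at least $c_0^2$ times the conditional probability that $A$ depends on $W$. The Efron–Stein inequality bounds the mean of this variance by $\sum_{e\in W^+}p_e(1-p_e)I_e$. Since $p_e(1-p_e)=O(\varepsilon)$, (5.4) follows.

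Each edge lies in $O(1/\varepsilon)$ of the sets $W^+$, so the sum of $\Pi$ over these blocks is at most $C_0\mathcal I$.

The remaining relevant blocks contain at most $CL$ edges, and for each such block $|Y[1_A]|\le C\sum_{e\in\text{block}}I_e$. Bessel's inequality gives $\sum_ep_e(1-p_e)I_e^2\le1$, so these edges contribute at most $C\sqrt L$ to $\mathcal I$. For $\varepsilon$ small, (5.3) now yields
$$\sum_{\text{blocks}}Y[1_A]\ge\tfrac14\mathcal I-C\sqrt L .$$
Integrate (5.2) over $\theta\in[0,1]$. Since $\gamma>1/4$, some field satisfies
$$\mathcal I\le C\zeta^{-2}+C\sqrt L\le CL^{2\gamma}. \tag{5.5}$$

*Step 3: every such field has many pivotal edges.* By our assumption, (P4) applies to this field $\phi$. Let $\gamma'\in(3/8,1]$ and $\eta>0$. Put $R=c'L^{\gamma/\gamma'}$, with $c'$ small. At all scales up to $R$, the field has small Hölder norm for the exponent $\gamma'$, so (4.1) is available with that exponent.

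Fix a large $K$, and let $d$ be large with $Kd\le R$. Let $\psi$ equal $\phi$ on $\Lambda_{Kd}\setminus\Lambda_d$. Off $\Lambda_{2Kd}\setminus\Lambda_{d/2}$, let it equal the constant field with $u=v=0$. Comparing $\psi$ with that constant field by (4.1), and using (P2), we obtain for $c'$ small
$$\pi_4^\phi(d,Kd)\ge\pi_4^\psi(d/4,4Kd)\ge K^{-5/4-\eta/2}.$$
This holds about every centre. The constant of quasi-multiplicativity does not depend on $K$, so for $K$ large
$$\pi_4^\phi(1,R)\ge cR^{-5/4-\eta}.$$

Cover $\Lambda_{3L}\setminus\Lambda_{2L}$ by a grid of boxes of radius $R$. By the usual lowest-crossing construction [14], with probability at least $c$ one of them has five disjoint arms to distance $L/2$, four of which alternate. By Reimer's inequality and the one-arm bound, the four-arm probabilities of these boxes therefore sum to at least $c(L/R)^{c_1}$. Here $c_1>0$ depends only on the assumed box-crossing constants. By (P4),
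$$\mathcal I\ge c\,R^{3/4-\eta}\,(L/R)^{c_1}.$$

As $\gamma'\downarrow3/8$ and $\eta\downarrow0$, the exponent of $L$ on the right tends to $2\gamma+c_1(1-8\gamma/3)$, which exceeds $2\gamma$. This contradicts (5.5) for large $L$. ∎
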